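# Existence and stability of time periodic Boltzmann flows past an obstacle at arbitrary Mach number

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hard sphere gas flowing past a convex body in $\mathbb R^3$ is considered. For every nonzero velocity at infinity, whether subsonic, sonic or supersonic, and for time periodic wall data of any size, a nonnegative time periodic solution of the Boltzmann equation is constructed when the Knudsen number is large. The solution is stationary if the wall data are. It is asymptotically stable, it is attained by the gas starting from the uniform stream, and near the body it agrees with the free molecular flow up to the inverse Knudsen number. The spectral decomposition of the Poincaré map shows that the disturbance belongs to $L^p$ with $p<3$ at every Mach number. This makes the linearization at the periodic flow a perturbation of the semigroup in the whole space.

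**Keywords:** Boltzmann equation, exterior domain, supersonic flow, time periodic solution, stability

**MSC2020:** Primary 35Q20; Secondary 35B10, 35B35, 76P05

## 1 Introduction

We study the Boltzmann equation for hard spheres
$$\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad x\in\Omega:=\mathbb R^3\setminus\operatorname{int}(\varepsilon\mathcal O),\quad v\in\mathbb R^3.\tag{1.1}$$
Here $\mathcal O$ is a convex body with $C^1$ boundary contained in the unit ball. The mean free path is of order one, so $1/\varepsilon$ is the Knudsen number. The collision operator is
$$Q(F,G)=Q^+(F,G)-\tfrac12\big(F\nu[G]+G\nu[F]\big),\qquad \nu[G](v)=\int|v-v_*|G(v_*)\,dv_*,$$
$$Q^+(F,G)(v)=\frac1{4\pi}\int_{\mathbb R^3}\int_{S^2}|v-v_*|F(v')G(v_*')\,d\omega\, dv_*,$$
where $v',v_*'=\frac12(v+v_*\pm|v-v_*|\omega)$. Both $Q$ and $Q^+$ are symmetric. At infinity the gas is a uniform stream:
$$F\to\mu(v):=(2\pi)^{-3/2}e^{-|v-U|^2/2}\quad(|x|\to\infty),\qquad U\ne0.\tag{1.2}$$
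The Mach number is $|U|/\sqrt{5/3}$.

Let $n$ be the unit normal on $\partial\Omega$ pointing into the gas. For $v\cdot n>0$ we impose Maxwell's boundary condition
$$F=\mathcal RF:=(1-\alpha)F\big(v-2(v\cdot n)n\big)+\frac{\alpha}{2\pi\theta^2}\,e^{-\frac{|v-u|^2}{2\theta}}\int_{v_*\cdot n<0}F(v_*)|v_*\cdot n|\,dv_*.\tag{1.3}$$
The accommodation coefficient $\alpha$, the wall temperature $\theta$ and the wall velocity $u$ are Borel functions on $\mathbb R\times\partial\Omega$. They are $T$-periodic in $t$, and for some $M\ge1$,
$$0\le\alpha\le1,\qquad M^{-1}\le\theta\le M,\qquad |u|\le M,\qquad u\cdot n=0.\tag{1.4}$$
We ask whether (1.1)–(1.3) has a stable stationary or time periodic solution when $U$ is not small.

Ukai–Asano [19, 20] proved the existence and stability of a stationary flow past a convex obstacle for small $|U|$. Esposito–Guo–Marra [11] constructed stationary exterior flows in the incompressible limit, where the Mach and Knudsen numbers are both small. Stationary solutions far from equilibrium have been obtained in bounded regions; see Maslova [17] for large Knudsen numbers and Arkeryd–Nouri [1] for truncated collision kernels.

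Time periodic solutions in the whole space were obtained by Ukai [18] for small sources and by Duan–Ukai–Yang–Zhao [7] for small forces in dimensions five and higher. Duan–Ni [5] recently treated small forces in $\mathbb R^3$; see also [6, 16]. Duan–Wang–Zhang [9] considered small periodic variations of the wall temperature in a bounded domain. As far as we know, the exterior problem has remained open for velocities that are not small, even for stationary data and even at large Knudsen number.

We solve this problem at large Knudsen number, with no restriction on the size of $U$ or $M$. Fix $2<p<3$ and define $q\in(6,\infty)$ by $\frac1p+\frac1q=\frac12$. For small $\varepsilon$ we construct a periodic solution $F_{per}\ge0$ with $F_{per}-\mu\in L^p_x\cap L^\infty_x$. Small perturbations in $L^1_x\cap L^\infty_x$ satisfy
$$\|F(t)-F_{per}(t)\|_r\le C(1+t)^{-\frac32(1-\frac1r)},\qquad2\le r\le q.\tag{1.5}$$
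These are the rates of the linearized equation without an obstacle.

We also prove that the solution with $F(0)=\mu$ converges to $F_{per}$. This is the kinetic analogue of Finn's starting problem (cf. [12]). Finally, we justify the free molecular approximation with an error $O(\varepsilon)$, the order predicted by the formal theory of nearly free molecular flows (cf. [4]). The case in which neither $U$ nor $\varepsilon$ is small is not settled here.

The method comes from the work of Kagei–Takeda [15] on viscoelastic waves. They obtain spatial integrability of a periodic solution from the low frequency behavior of the Poincaré map. By the Hölder inequality, this integrability allows the linearized terms to be treated as a perturbation of the constant coefficient semigroup.

Let $\mathcal A_\xi$ be the Fourier symbol of the linearization of (1.1) at $\mu$. In our problem,
$$\|(I-e^{T\mathcal A_\xi})^{-1}\|\le C\sum_j\frac1{\big|U\cdot\xi+c_j|\xi|\big|+|\xi|^2},\qquad c_j\in\{0,\pm\sqrt{5/3}\},\quad|\xi|\le1.\tag{1.6}$$
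The cruder bound $|\xi|^{-2}$ would give $L^p$ only for $p>3$. The right side of (1.6) gives every $p>2$, even when the acoustic denominators degenerate on a cone. For the far field $h_{per}$ and a perturbation $g$ we then use
$$\|h_{per}\,g\|_{L^2}\le\|h_{per}\|_{L^p}\|g\|_{L^q},\qquad\|h_{per}\,g\|_{L^{q'}}\le\|h_{per}\|_{L^p}\|g\|_{L^2}.$$
The corresponding Duhamel kernel decays like $t^{-\frac3{2p}-\frac12}$, which is integrable exactly when $p<3$.

A difficulty absent from [15] is that $F_{per}-\mu$ is not small. It is of order one for molecules coming from the wall. Moreover, slow molecules collide before they can leave the neighborhood of the body. We therefore write $F=\mu+h+f$. The part $h$ is small and solves an equation in the whole space, passing through the body. The part $f$ is large, corrects the boundary condition, and is carried only by the two exceptional classes of molecules. Its effect on $h$ is small because the body is crossed quickly and subtends a small solid angle from a distance.

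Section 2 formulates the problem and states the results. Section 3 collects the facts on the collision operator. Section 4 treats the linear problem in the whole space. Existence and the free molecular limit are proved in Section 5, and stability and attainability in Section 6.

## 2 Main results

### 2.1 Notation

Fix $0<a<1/(2M)$ and put $\langle v\rangle=(1+|v|^2)^{1/2}$ and $w(v)=\langle v\rangle^{-4}e^{-a|v|^2}$. Functions are Borel and defined everywhere, and $L^\infty$ norms are genuine suprema. We set
$$\|h\|_r=\sup_vw(v)^{-1}\|h(\cdot,v)\|_{L^r},\qquad[S]_r=\|\langle v\rangle^{-1}S\|_r,\qquad\|h\|_{r\cap\infty}=\|h\|_r+\|h\|_\infty.$$
Functions on $\Omega$ are extended by zero. An additional index $\sigma\in[0,2]$ denotes a time weight, as in
$$\|h\|_{r;\sigma}=\sup_t(1+t_+)^\sigma\|h(t)\|_r,\qquad t_+=\max\{t,0\}.$$
With $p,q$ as above, let
$$\beta=\tfrac32\big(1-\tfrac1q\big)\in\big(\tfrac54,\tfrac32\big),\qquad\tau=\tfrac3{2p}-\tfrac12\in\big(0,\tfrac14\big),$$
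$$\|h\|_X=\|h\|_{2;3/4}+\|h\|_{q\cap\infty;\beta},\qquad\|h\|_Y=\|h\|_{p\cap\infty;0},\qquad\|h\|_Z=\|h\|_{q\cap\infty;\tau}.$$
Unless indicated otherwise, constants depend only on $U,T,M,a,p$. We always assume $\varepsilon\le1$.

A *solution* of (1.1), (1.3) is a function $F$ with $\|F(t)\|_\infty$ locally bounded that satisfies (1.3), and satisfies (1.1) in integrated form along every segment $s\mapsto(t+s,x+sv,v)$ lying over $\Omega$. For the initial value problem, (1.3) is imposed for $t>0$. Condition (1.2) is understood as $\|F(t)-\mu\|_p<\infty$.

### 2.2 Semigroup formulation of the linear problem

Let
$$\nu=\nu[\mu],\qquad\mathcal Kh=2Q^+(\mu,h)-\mu\,\nu[h],\qquad L=-\nu+\mathcal K,\qquad\mathcal A=-v\cdot\nabla_x+L.$$
The function $\nu$ is comparable to $\langle v\rangle$. Let $P$ be the orthogonal projection in $\mathcal H=L^2(\mu^{-1}dv)$ onto $\operatorname{span}\{\mu,v_i\mu,|v|^2\mu\}$. It is given by velocity moments, so it acts on all functions considered below. We have $PL=LP=0$ and $PQ(g,h)=0$.

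Define
$$\mathcal GS(t,x,v)=\int_0^\infty e^{-\nu s}S(t-s,x-sv,v)\,ds.$$
For $t_0\le0$, the problem
$$(\partial_t-\mathcal A)h=S\quad(t>t_0,\ x\in\mathbb R^3),\qquad h(t_0)=h_0\tag{2.1}$$
means
$$h=e^{-(t-t_0)\nu}h_0(x-(t-t_0)v,v)+\mathcal G\big(1_{t>t_0}(\mathcal Kh+S)\big).$$
The operator $\mathcal K$ is bounded on $\mathcal H$ and in each norm $\|\cdot\|_r$ (Section 3). Picard iteration therefore solves (2.1) uniquely on bounded time intervals, in each of these norms and in $L^2_x\mathcal H$. We denote by $\Pi S$ the limit, as $t_0\to-\infty$, of the solution with $h_0=0$. Its existence is proved in Section 4.

### 2.3 Representation formula of the periodic solution

By (1.4) there is a Gaussian $\mu_-(v)=ce^{-C|v|^2}$ such that $\mu\ge\mu_-$ and $\mathcal R\mu\ge\mu_-$. Fix $\nu_0>0$ with $\nu[\mu_-]\ge4\nu_0\langle v\rangle$, and put $\delta=\varepsilon^{1/2}$.

For $x\in\Omega$ let
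$$t_b(x,v)=\inf\{s\ge0:\ x-sv\in\operatorname{int}(\varepsilon\mathcal O)\}\in[0,\infty].$$
If $t_b<\infty$, then $v\cdot n>0$ at $x-t_bv$. By convexity,
$$t_b(x,v)=\infty\qquad\text{for }x\in\partial\Omega,\ v\cdot n\le0.\tag{2.2}$$
A function $f$ on $\mathbb R\times\Omega\times\mathbb R^3$ is called *admissible* if it vanishes whenever $|v|>\delta$ and $t_b=\infty$. Its fast and slow parts are measured by
$$|f|_{+}=\sup_{x,\ |v|>\delta}e^{\nu_0|x|}w^{-1}|f|,\qquad|f|_{-}=\sup_{x,\ |v|\le\delta}e^{\nu_0|x|}w^{-1}|f|.$$

Given $h$ on the whole space and an admissible $f$, put
$$G=\mu+h,\quad F=G+f,\quad E=Q^+(2G+f,f)-G\,\nu[f],\quad\tilde\nu=\max\{\nu[F],2\nu_0\langle v\rangle\}.$$
Then $Q(F,F)=Lh+Q(h,h)+E-\nu[F]f$. Hence $F$ solves (1.1), (1.3) provided that $\tilde\nu=\nu[F]$ in $\Omega$ and
$$(\partial_t-\mathcal A)h=Q(h,h)+1_{|v|>\delta}E\quad\text{in }\mathbb R^3,\tag{2.3}$$
$$(\partial_t+v\cdot\nabla_x+\tilde\nu)f=1_{|v|\le\delta}E\quad\text{in }\Omega,\qquad f=\mathcal R(G+f)-G\quad\text{on }\partial\Omega,\ v\cdot n>0.\tag{2.4}$$

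Write $I(s)=\int_0^s\tilde\nu(t-s',x-s'v,v)\,ds'$ and define $\Psi=\Psi(h,f)$ by
$$\Psi=1_{t_b<\infty}\,e^{-I(t_b)}b(t-t_b,x-t_bv,v)+1_{|v|\le\delta}\int_0^{t_b}e^{-I(s)}E(t-s,x-sv,v)\,ds,\tag{2.5}$$
where $b=\mathcal R(G+\Psi)-G$. This definition is not circular: by (2.2), the values of $\Psi$ that enter $b$ are given by the integral term alone. We denote by $\Psi_0$ the same map with $b$ replaced by $1_{t>0}\,b$.

Finally, set $J=J(h,f)=\mathcal G(1_{|v|>\delta}E)$. Since $(\partial_t-\mathcal A)J=1_{|v|>\delta}E-\mathcal KJ$, equations (2.3)–(2.4) follow from
$$h=\Phi(h,f):=J+\Pi\big(Q(h,h)+\mathcal KJ\big),\qquad f=\Psi(h,f).\tag{2.6}$$

### 2.4 Statements of main results

Let $U\ne0$, $T>0$, $M\ge1$ and $2<p<3$ be arbitrary. There are positive constants $\varepsilon_0,\eta_0,C$ such that the following four theorems hold for $0<\varepsilon\le\varepsilon_0$ and all $T$-periodic wall data satisfying (1.4).

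**Theorem 2.1.** *Problem (1.1)–(1.3) has a $T$-periodic solution $F_{per}\ge0$ with*
$$\sup_t\|F_{per}(t)-\mu\|_{p\cap\infty}\le C.$$
*Every period of $(\alpha,\theta,u)$ is a period of $F_{per}$. In particular, $F_{per}$ is stationary when the wall data are independent of $t$.*

The next result gives stability in a neighborhood whose size is independent of $\varepsilon$.

**Theorem 2.2.** *Let $F_0\ge0$ and $\eta:=\|F_0-F_{per}(0)\|_{1\cap\infty}\le\eta_0$. Then (1.1)–(1.3) has a unique global solution with $F(0)=F_0$. It is nonnegative, and for $t\ge0$ and $2\le r\le q$,*
$$\|F(t)-F_{per}(t)\|_r\le C\eta(1+t)^{-\frac32(1-\frac1r)},\qquad\|F(t)-F_{per}(t)\|_\infty\le C\eta(1+t)^{-\beta}.$$

The uniform stream is in general not close to $F_{per}(0)$. It is nevertheless attracted to the periodic flow.

**Theorem 2.3.** *Problem (1.1)–(1.3) has a unique global solution with $F(0)=\mu$. It is nonnegative and satisfies*
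$$\|F(t)-F_{per}(t)\|_{q\cap\infty}\le C(1+t)^{-\tau}.$$

The free molecular flow $F_{fm}$ equals $\mu(v)$ if $t_b=\infty$, and equals $(\mathcal R\mu)(t-t_b,x-t_bv,v)$ otherwise.

**Theorem 2.4.** *For $t\in\mathbb R$, $x\in\Omega$ and $v\neq0$,*
$$|F_{per}-F_{fm}|\le C\big(\varepsilon+1_{t_b<\infty}|x|\big)\frac{\langle v\rangle}{|v|}\,w(v).$$
*In particular, the stress and the energy flux at every point of the wall differ from their free molecular values by at most $C\varepsilon$.*

## 3 Preliminaries

We first recall the classical spectral theory of $\mathcal A_\xi=-iv\cdot\xi+L$ on $\mathcal H$. The references treat $U=0$. A translation in $v$ multiplies the semigroup by $e^{-itU\cdot\xi}$ and gives the following form.

**Lemma 3.1** (Ellis–Pinsky [10]; see Ukai–Yang [21]). *The operator $\mathcal K$ is bounded on $\mathcal H$. There are $\xi_0,c>0$ such that $\|e^{t\mathcal A_\xi}\|\le Ce^{-ct}$ for $|\xi|\ge\xi_0$, and*
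$$\Big\|e^{t\mathcal A_\xi}-\sum_{j=1}^5e^{t\lambda_j(\xi)}P_j(\xi)\Big\|\le Ce^{-ct}\qquad(0<|\xi|\le\xi_0).$$
*Here $\|P_j\|\le C$, $\|P_j(I-P)\|\le C|\xi|$, $\operatorname{Re}\lambda_j\le-c|\xi|^2$, and*
$$\lambda_j=-i(U\cdot\xi+c_j|\xi|)-d_j|\xi|^2+O(|\xi|^3),\qquad d_j>0,\quad c_j\in\{0,\pm\sqrt{5/3}\}.$$

All gain terms will be controlled by the single kernel
$$\kappa(v,v')=|v-v'|^{-1}\big(\langle v'\rangle^{-4}+\langle v-v'\rangle^{-4}\big).$$
Bounds of the gain term by a velocity integral of one factor were used for large amplitude solutions by Duan–Wang [8].

**Lemma 3.2.** *The operator $\mathcal K$ is an integral operator in $v$. If $|G|\le w$, then*
$$|Q^+(G,g)(v)|+|\mathcal Kg(v)|\le Cw(v)\int\kappa(v,v')\frac{|g(v')|}{w(v')}\,dv'.\tag{3.1}$$
*For $y\in\mathbb R^3$, $\rho>0$, and any cone $\Gamma$ with vertex $0$ and solid angle $\vartheta^2$,*
$$\int\kappa\,\frac{\langle v'\rangle}{|v'|}\,dv'\le C,\qquad\int\kappa\,\langle v'\rangle\,dv'\le C\langle v\rangle,\qquad\int_{|v'-y|\le\rho}\kappa\,dv'\le C\rho^2,\tag{3.2}$$
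$$\int_\Gamma\kappa\,dv'\le C(\vartheta\langle v\rangle)^{6/5}.\tag{3.3}$$

*Proof.* Carleman's representation [3] reads
$$Q^+(G,g)(v)=C\int\frac{g(v')}{|v-v'|}\int_{(v_*'-v)\perp(v'-v)}G(v_*')\,dS(v_*')\,dv'.$$
Here $v_*=v_*'-(v-v')$ and $|v'|^2+|v_*'|^2=|v|^2+|v_*|^2$. One of $\langle v'\rangle,\langle v_*'\rangle$ is at least $\langle v\rangle/\sqrt2$, so
$$w(v')w(v_*')\le Cw(v)\,e^{-a|v_*|^2}\big(\langle v'\rangle^{-4}+\langle v_*'\rangle^{-4}\big).$$
Also $\langle v_*'\rangle^{-4}\le C\langle v_*\rangle^4\langle v-v'\rangle^{-4}$. As $v_*'$ runs over a plane, so does $v_*$, and integration gives (3.1) for $Q^+$. The bound for $\mathcal K$ follows since $\langle v\rangle^2\mu\le Cw$.

The estimates (3.2) follow by direct integration. For (3.3), let $y=0$ or $y=v$. The Hölder inequality gives
$$\int_\Gamma\frac{\langle v'-y\rangle^{-4}}{|v-v'|}dv'\le\Big(\int\frac{\langle v'-y\rangle^{-4}}{|v-v'|^{5/2}}dv'\Big)^{2/5}\Big(\vartheta^2\int_0^\infty\frac{\rho^2\,d\rho}{\langle\rho-|y|\rangle^4}\Big)^{3/5}\le C(\vartheta\langle y\rangle)^{6/5}.\qquad\square$$

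**Lemma 3.3.** *For $1\le r\le\infty$, $\frac1r=\frac1{r_1}+\frac1{r_2}$ and $0\le\sigma\le2$,*
$$\|\mathcal Kh\|_r\le C\|h\|_r,\qquad[Q(h,g)]_r\le C\|h\|_{r_1}\|g\|_{r_2},\qquad\|\mathcal GS\|_{r;\sigma}\le C[S]_{r;\sigma}.\tag{3.4}$$

*Proof.* Apply the Minkowski and Hölder inequalities in $x$. Then use Lemma 3.2, $\nu[w]\le C\langle v\rangle$, and $\int_0^\infty\langle v\rangle e^{-\nu s}(1+s)^2ds\le C$. $\square$

## 4 Estimates for $e^{t\mathcal A}$ and $\Pi$

Let $h$ solve (2.1) with $\|h_0\|_{2\cap\infty}+[S]_{2\cap\infty;0}<\infty$. For a hot wall the weight $w$ does not belong to $\mathcal H$. We therefore use a splitting of the type introduced by Caflisch [2] (see also [13]). Define $h_1$ by
$$(\partial_t+v\cdot\nabla_x+\nu-1_{|v|>R}\mathcal K)h_1=S,\qquad h_1(t_0)=h_0.\tag{4.1}$$
Since $[1_{|v|>R}\mathcal Kg]_r\le CR^{-1}\|g\|_r$, we can fix $R$ so large that a Neumann series gives
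$$\|h_1\|_{r;\sigma}\le C(\|h_0\|_r+[S]_{r;\sigma}),\qquad1\le r\le\infty,\quad0\le\sigma\le2.\tag{4.2}$$
The same series solves the equation in (4.1) on the whole time axis. That solution is periodic when $S$ is.

The remainder $h_2=h-h_1$ solves (2.1) with zero initial value and source $z=1_{|v|\le R}\mathcal Kh_1$. This source takes values in $L^2_x\mathcal H$, so
$$\hat h_2(t,\xi)=\int_{t_0}^te^{(t-s)\mathcal A_\xi}\hat z(s,\xi)\,ds.\tag{4.3}$$
Take $\chi\in C_0^\infty(\{|\xi|<1\})$ with $\chi=1$ for $|\xi|\le\frac12$. Put $h_L=\chi(D)h_2$ and $h_H=h_2-h_L$.

Write $|g|_r=\big\|\,\|g\|_{L^r_x}\big\|_{\mathcal H}$. The Hausdorff–Young and Minkowski inequalities give
$$|g|_r\le C\|\hat g\|_{L^{r'}_\xi\mathcal H},\qquad\|\hat g\|_{L^{\ell'}_\xi\mathcal H}\le C|g|_\ell,\qquad1\le\ell\le2\le r\le\infty.\tag{4.4}$$

### 4.1 Low frequency parts

Let $m(\xi)$ denote the sum on the right side of (1.6).

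**Lemma 4.1.** *For $0<|\xi|\le1$ and $N\ge1$,*
$$\Big\|\sum_{k=0}^{N-1}e^{kT\mathcal A_\xi}\Big\|\le Cm(\xi).$$
*In particular, (1.6) holds. Moreover, $m\in L^{p'}(\{|\xi|\le1\})$.*

*Proof.* For small $\xi$, Lemma 3.1 bounds the sum by $C+C\sum_j|1-e^{T\lambda_j}|^{-1}$, and
$$|1-e^{T\lambda_j}|\ge c|\lambda_j|\ge c\big(\big|U\cdot\xi+c_j|\xi|\big|+|\xi|^2\big).$$
For the remaining $\xi$ the sum is bounded, while $m\ge c$. In polar coordinates with axis $U$, the integral of the $p'$-th power of the $j$-th term of $m$ is
$$2\pi\int_0^1\rho^{2-p'}\int_{-1}^1\big(\big||U|y+c_j\big|+\rho\big)^{-p'}dy\,d\rho\le\frac C{|U|}\int_0^1\rho^{3-2p'}d\rho.$$
This is finite because $1<p'<2$. No relation between $|U|$ and $c_j$ is needed. $\square$

**Proposition 4.2.** *Let $1\le\ell\le2\le r\le\infty$, where $\ell$ may be chosen differently on different parts of the interval of integration. Then*
$$|h_L(t)|_r\le C\int_{t_0}^t(1+t-s)^{-\frac32(\frac1\ell-\frac1r)}\|h_1(s)\|_\ell\,ds.\tag{4.5}$$
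*If $PS=0$ and $h_0=0$, then*
$$|h_L(t)|_r\le C\|h_1(t)\|_r+C\int_{t_0}^t(1+t-s)^{-\frac32(\frac1\ell-\frac1r)-\frac12}\|h_1(s)\|_\ell\,ds.\tag{4.6}$$
*If $h_1$ is $T$-periodic, then*
$$|h_L(t)|_p\le C\|h_1\|_{1;0}.\tag{4.7}$$

*Proof.* We have $|z|_\ell\le C\|h_1\|_\ell$, and $\|e^{t\mathcal A_\xi}\|\le Ce^{-ct|\xi|^2}$ for $|\xi|\le1$. Thus (4.5) follows from (4.3), (4.4) and the Hölder inequality in $\xi$.

For (4.6), write (4.1) as $(\partial_t-\mathcal A)h_1=S-z$ and apply $P$. This gives $\partial_tPh_1+P(v\cdot\nabla_xh_1)=-Pz$. Hence $h_3=h_2+Ph_1$ satisfies
$$(\partial_t-\mathcal A)h_3=(I-P)z+\operatorname{div}_x\big(vPh_1-P(vh_1)\big),\qquad h_3(t_0)=0.$$
We have $|vPh_1-P(vh_1)|_\ell\le C\|h_1\|_\ell$. By Lemma 3.1, for $|\xi|\le1$,
$$\|e^{t\mathcal A_\xi}(I-P)\|+|\xi|\,\|e^{t\mathcal A_\xi}\|\le C\big(|\xi|e^{-ct|\xi|^2}+e^{-ct}\big).$$
The preceding argument now bounds $\chi(D)h_3$ by the integral in (4.6), and $|\chi(D)Ph_1|_r\le C\|h_1\|_r$.

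For (4.7), let $NT\le t-t_0<(N+1)T$. Since $z$ is periodic,
$$\hat h_2(t)=\sum_{k=0}^{N-1}e^{kT\mathcal A_\xi}\int_0^Te^{s\mathcal A_\xi}\hat z(t-s)\,ds+\int_{NT}^{t-t_0}e^{s\mathcal A_\xi}\hat z(t-s)\,ds.$$
Therefore $\|\hat h_2(t,\xi)\|_{\mathcal H}\le Cm(\xi)\|h_1\|_{1;0}$ for $|\xi|\le 1$. Lemma 4.1 and (4.4) finish the proof. $\square$

### 4.2 High frequency parts

The next proposition reduces all weighted norms to the low frequency part. Its proof uses the double iteration of the $L^2$–$L^\infty$ method of Guo [14].

**Proposition 4.3.** *For $2\le r\le\infty$ and $0\le\sigma\le2$, uniformly in $t_0\le 0$,*
$$\|h\|_{r\cap\infty;\sigma}\le C\Theta,\qquad\Theta:=\|h_0\|_{2\cap\infty}+[S]_{2\cap\infty;\sigma}+\sup_t(1+t_+)^\sigma|h_L(t)|_r.$$

*Proof.* We work on a bounded time interval, where the left side is finite. The constants will not depend on the interval. By (4.2), (4.3), Lemma 3.1 and the Plancherel theorem,
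$$(1+t_+)^\sigma\big(\|h_1(t)\|_{2\cap\infty}+|h_H(t)|_2+|h_L(t)|_r\big)\le C\Theta.\tag{4.8}$$

Let $\mathcal K_N$ be obtained by restricting the kernel of $\mathcal K$ to $|v|,|v'|\le N$ and $|v-v'|\ge1/N$. This kernel is bounded. By (3.2), $[(\mathcal K-\mathcal K_N)g]_\ell\le CN^{-1}\|g\|_\ell$ for every $\ell$. Hence
$$h=g+\mathcal G\mathcal K_Nh,\qquad\|g\|_{\ell;\sigma}\le C\Theta+CN^{-1}\|h\|_{\ell;\sigma}\quad(\ell=r,\infty).\tag{4.9}$$
Iterating once gives $h=g+\mathcal G\mathcal K_Ng+\mathcal G\mathcal K_N\mathcal G\mathcal K_Nh$. The norm of $\mathcal G\mathcal K_N$ is bounded independently of $N$, and
$$\frac{|\mathcal K_N\mathcal G\mathcal K_Nh|}{w}\le C_N\int_0^{t-t_0}e^{-\nu_0s}\iint_{|v'|,|v''|\le N}|h(t-s,x-sv',v'')|\,dv'dv''ds.$$

For $s\le s_0$ we estimate $h$ by its supremum. For $s\ge s_0$ we substitute $y=x-sv'$ and cover $\{|y-x|\le sN\}$ by unit balls. The inner double integral is then at most
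$$C_{N,s_0}\big(\|h_1\|_\infty+|h_L|_r+|h_H|_2\big)(t-s).$$
With (4.8) we obtain
$$\|h\|_{\infty;\sigma}\le C_{N,s_0}\Theta+(CN^{-1}+C_Ns_0)\|h\|_{\infty;\sigma}.$$
Choosing first $N$ and then $s_0$ gives $\|h\|_{\infty;\sigma}\le C\Theta$.

Consequently $h_H=(1-\chi(D))(h-h_1)$ satisfies $\|h_H\|_{\infty;\sigma}\le C\Theta$. Interpolation with (4.8) yields
$$\|\mathcal K_Nh(t)\|_r\le C_N\int_{|v|\le N}\|h(t,\cdot,v)\|_{L^r}\,dv\le C_N\Theta(1+t_+)^{-\sigma}.$$
The estimate in $L^r$ now follows from (4.9). $\square$

### 4.3 Estimates of the solution operators

**Proposition 4.4.** *Let $S=S_0+S_1$ with $PS_1=0$.*

(i) *The solution of (2.1) with $t_0=0$ satisfies*
$$\|h\|_X\le C\big(\|h_0\|_{1\cap\infty}+[S_0]_{1\cap\infty;\beta}+[S_1]_{q';3/4}+[S_1]_{2\cap\infty;\beta}\big).\tag{4.10}$$

(ii) *The operator $\Pi$ is defined on sources with $[S]_{\frac p2\cap\infty;0}<\infty$. It commutes with time translations, and $(\partial_t-\mathcal A)\Pi S=S$. For such sources,*
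$$\|\Pi S_1\|_Y\le C[S_1]_{\frac p2\cap\infty;0},\tag{4.11}$$
$$\|\Pi S_0\|_Y+\|\Pi(1_{t>0}S_0)\|_Y\le C[S_0]_{1\cap\infty;0}\quad\text{if }S_0\text{ is }T\text{-periodic},\tag{4.12}$$
$$\|\Pi(1_{t>0}S_0)\|_Y\le C[S_0]_{1\cap\infty;\tau},\tag{4.13}$$
$$\|\Pi S\|_Z\le C\big([S_0]_{1\cap\infty;\tau}+[S_1]_{2\cap\infty;\tau}\big).\tag{4.14}$$

*Proof.* We treat $h_0$, $S_0$ and $S_1$ separately. By Proposition 4.3 it suffices to estimate $h_L$. When $S=0$, (4.2) with $\sigma=2$ and (4.5) give
$$\|e^{t\mathcal A}h_0\|_{r\cap\infty}\le C(1+t)^{-\frac32(\frac1\ell-\frac1r)}\|h_0\|_{\ell\cap\infty},\qquad 1\le\ell\le2\le r\le\infty.\tag{4.15}$$
For the sources we use (4.2) and the following decay exponents of the kernels.

| Source | Estimate | $(\ell,r)$ | Exponent |
|---|---|---|---|
| $S_0$ | (4.5) | $(1,2)$ | $3/4$ |
| $S_0$ | (4.5) | $(1,p)$ | $1-\tau$ |
| $S_0$ | (4.5) | $(1,q)$ | $\beta$ |
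| $S_1$ | (4.6) | $(q',2),\ (2,q),\ (p/2,p)$ | $1+\tau$ |
| $S_1$ | (4.6) | $(q',q)$ | $\beta+\frac12-\frac3{2q}>\beta+\frac14$ |

(i) Since $\beta>1$, the contribution of $S_0$ decays with exponent $\frac34$ for $r=2$ and with exponent $\beta$ for $r=q$. For $S_1$ and $r=2$ we use
$$\int_0^t(1+t-s)^{-1-\tau}(1+s)^{-3/4}ds\le C(1+t)^{-3/4}.$$
For $r=q$ we take $\ell=q'$ on $[0,t/2]$ and $\ell=2$ on $[t/2,t]$. Then
$$\int_0^{t/2}(1+t-s)^{-\beta-\frac14}(1+s)^{-\frac34}ds+\int_{t/2}^t(1+t-s)^{-1-\tau}(1+s)^{-\beta}ds\le C(1+t)^{-\beta}.$$

(ii) Consider two solutions with zero data at the times $t_0$ and $t_0'\in[t_0-1,t_0]$. By (4.15) they differ in $\|\cdot\|_\infty$ by at most
$$C(1+t-t_0)^{-3/p}[S]_{\frac p2\cap\infty;0}.$$
Since $3/p>1$, the limit $\Pi S$ exists, uniformly for $t$ bounded below. It solves the equation, and $\Pi$ commutes with translations. By Fatou's lemma it remains to prove the bounds uniformly in $t_0$.

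Estimate (4.11) follows from $1+\tau>1$. Estimates (4.13) and (4.14) follow from $\beta>1+\tau$ and
$$\int_0^t(1+t-s)^{\tau-1}(1+s)^{-\tau}ds\le C,\qquad\int_{-\infty}^t(1+t-s)^{-1-\tau}(1+s_+)^{-\tau}ds\le C(1+t_+)^{-\tau}.$$

For (4.12), let $h_1$ be the periodic solution of the equation in (4.1) with source $S_0$. By (4.7), the solution of (2.1) with $h_0=h_1(t_0)$ is bounded in $Y$ by $C[S_0]_{1\cap\infty;0}$. By (4.15), so is $e^{(t-t_0)\mathcal A}h_1(t_0)$. Their difference is the solution with zero initial value. Taking $t_0=0$ and letting $t_0\to-\infty$ give the two bounds in (4.12). $\square$

## 5 Existence and the free molecular limit

### 5.1 Estimates for the effect of the wall

Put
$$\gamma(x,v)=\min\Big\{1,\Big(\frac{\varepsilon\langle v\rangle}{|x|}\Big)^{6/5}\Big\}+\langle v\rangle\min\Big\{1,\frac{\varepsilon^2}{|x|^2}\Big\}.$$
Both powers exceed one. Hence
$$\gamma\le2\langle v\rangle\min\Big\{1,\frac\varepsilon{|x|}\Big\},\qquad\int_{\mathbb R}\gamma(x-sv,v)\,ds\le C\varepsilon\frac{\langle v\rangle}{|v|}.\tag{5.1}$$
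The last quantity is at most $C\delta$ when $|v|>\delta$.

**Lemma 5.1.** *For every admissible $f$ and every $G$,*
$$|Q^+(G,f)|+|G\,\nu[f]|\le C\|G\|_\infty\,w\,e^{-\nu_0|x|}\big(\gamma|f|_++\varepsilon\langle v\rangle|f|_-\big).$$

*Proof.* For fixed $x$, the fast part of $f$ is supported in a cone of solid angle at most $C\min\{1,\varepsilon^2/|x|^2\}$. The slow part is supported in a ball of radius $\delta$, and $\delta^2=\varepsilon$. The bound for $Q^+$ follows from Lemma 3.2. The bound for $\nu[f]$ follows from $|v-v_*|\le\langle v\rangle\langle v_*\rangle$. $\square$

Let $\mathbb B$ be the set of pairs $(h,f)$ on the whole time axis such that $f$ is admissible and
$$\|h\|_{\infty;0}\le1,\qquad|f|_{+;0}\le A_+,\qquad|f|_{-;0}\le A_-.$$

**Lemma 5.2.** *There are constants $A_\pm$ such that the following holds for small $\varepsilon$, both for $\Psi$ and for $\Psi_0$.*

(i) *If $(h,f)\in\mathbb B$, then $\Psi(h,f)$ is admissible, $|\Psi|_{\pm;0}\le A_\pm$, and*
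$$|J|\le C\varepsilon\frac{\langle v\rangle}{|v|}w,\qquad\|J\|_{1\cap\infty;0}\le C\delta,\qquad\|\mathcal KJ\|_{1\cap\infty;0}\le C\varepsilon.\tag{5.2}$$

(ii) *For $(h,f),(h',f')\in\mathbb B$, let $D_0=\|h-h'\|_{\infty;\sigma}$ and $D_\pm=|f-f'|_{\pm;\sigma}$. Then*
$$\begin{aligned}
|\Psi-\Psi'|_{+;\sigma}&\le C(D_0+\delta D_++\varepsilon D_-),\\
|\Psi-\Psi'|_{-;\sigma}&\le C(D_0+D_++\varepsilon D_-),\\
\|J-J'\|_{1\cap\infty;\sigma}&\le C\delta(D_0+D_++D_-).
\end{aligned}\tag{5.3}$$

*Proof.* We use two observations. First, the weights can be moved along a characteristic, because
$$e^{-I(s)}e^{\nu_0|x|}(1+t_+)^\sigma\le Ce^{-\nu_0\langle v\rangle s/2}\,e^{\nu_0|x-sv|}\big(1+(t-s)_+\big)^\sigma.$$
Second, specular reflection preserves $|v|$, so
$$\mathcal Rw\le Cw,\qquad\mathcal R(1_{|v|\le\delta}w)\le(1_{|v|\le\delta}+C\delta^4)w.\tag{5.4}$$

(i) Admissibility is clear from (2.5). Split $f=f_++f_-$ into its fast and slow parts, and write
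$$Q^+(f,f)=Q^+(f_+,f_+)+Q^+(f+f_+,f_-).$$
Lemma 5.1 gives, with $C_1$ independent of $A_\pm$,
$$|E|_{-;0}\le C_1(1+A_+)^2+C_1\varepsilon(1+A_++A_-)^2=:e_0.$$
The integral term in (2.5) is at most $Ce_0\,1_{|v|\le\delta}\,we^{-\nu_0|x|}$. By (2.2) and (5.4),
$$|b|\le C(1+\delta^4e_0+1_{|v|\le\delta}e_0)w.$$
Therefore, with $C_2$ independent of $A_\pm$,
$$|\Psi|_{+;0}\le C_2(1+\delta^4e_0),\qquad|\Psi|_{-;0}\le C_2(1+e_0).$$
Choose $A_+=2C_2$, then $A_-=C_2(2+C_1(1+A_+)^2)$, and finally $\varepsilon$ small. This gives $|\Psi|_{\pm;0}\le A_\pm$.

With $A_\pm$ fixed, Lemma 5.1 gives
$$|E|\le Cwe^{-\nu_0|x|}(\gamma+\varepsilon\langle v\rangle).\tag{5.5}$$
By (5.1) we obtain the pointwise bound for $J$ and $\|J\|_{1;0}\le C[E]_{1;0}\le C\varepsilon$. Since $J=0$ for $|v|\le\delta$, we also have $\|J\|_{\infty;0}\le C\delta$. The bounds for $\mathcal KJ$ follow from (3.4) and the first inequality in (3.2).

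(ii) By the symmetry of $Q^+$,
$$E-E'=2Q^+(h-h',f)+Q^+(2G'+f+f',f-f')-(h-h')\nu[f]-G'\nu[f-f'].$$
Lemma 5.1 yields
$$(1+t_+)^\sigma|E-E'|\le Cwe^{-\nu_0|x|}\big(\gamma(D_0+D_+)+\varepsilon\langle v\rangle(D_0+D_-)\big).$$
This gives the estimate of $J-J'$ as in (i).

The difference $\varphi=\Psi-\Psi'$ solves
$$(\partial_t+v\cdot\nabla_x+\tilde\nu)\varphi=1_{|v|\le\delta}(E-E')-(\tilde\nu-\tilde\nu')\Psi'.$$
Its boundary value is $\mathcal R(h-h'+\varphi)-(h-h')$, multiplied by $1_{t>0}$ in the case of $\Psi_0$. Since $|\tilde\nu-\tilde\nu'|\le|\nu[F-F']|$, the right side is at most
$$C(1+t_+)^{-\sigma}we^{-\nu_0|x|}\big(\langle v\rangle D_0+\gamma D_++\varepsilon\langle v\rangle D_-\big).$$
By (5.1), its damped integral along a characteristic contributes $C(D_0+\delta D_++\varepsilon D_-)$ for $|v|>\delta$, and $C(D_0+D_++\varepsilon D_-)$ for $|v|\le\delta$. The values of $\varphi$ arriving at the wall consist of this integral alone, and they vanish for $|v|>\delta$. Estimating the boundary term by (5.4) proves (5.3). $\square$

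The system (5.3) is triangular up to small terms, which suggests the following metrics. For $(W,\sigma)=(X,\beta)$, $(Y,0)$ or $(Z,\tau)$, set
$$d_W=\|h-h'\|_W+\delta^{1/3}|f-f'|_{+;\sigma}+\delta^{2/3}|f-f'|_{-;\sigma}.$$
Then (5.3) and (3.4) imply
$$\delta^{1/3}|\Psi-\Psi'|_{+;\sigma}+\delta^{2/3}|\Psi-\Psi'|_{-;\sigma}+\|J-J'\|_{1\cap\infty;\sigma}+\|\mathcal K(J-J')\|_{1\cap\infty;\sigma}\le C\delta^{1/3}d_W.\tag{5.6}$$

The next lemma removes the truncation in $\tilde\nu$ and proves nonnegativity.

**Lemma 5.3.** *There is $r_1>0$ such that the following holds for small $\varepsilon$. Let $(h,f)\in\mathbb B$ satisfy $\|h\|_{\infty;0}\le r_1$ and $f=\Psi(h,f)$. Suppose that (2.3) holds for all $t\in\mathbb R$, or for all $t>0$. In the latter case $\Psi$ may be replaced by $\Psi_0$, and the initial value of $F=\mu+h+f$ is assumed nonnegative. Then $F$ is a nonnegative solution of (1.1), (1.3) on that time interval.*

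*Proof.* For $|v|>\delta$, (2.5) and (5.4) show that $F$ is a convex combination of $\mu$ and a value of $\mathcal R\mu$, up to an error $C(r_1+\delta)w$. Thus
$$F\ge\mu_--C(r_1+\delta)w\qquad(x\in\Omega,\ |v|>\delta).\tag{5.7}$$
Since $|F|\le Cw$ for all $v$, it follows that $\nu[F]\ge(4\nu_0-C(r_1+\delta))\langle v\rangle$. For small $r_1$ and $\varepsilon$ we get $\tilde\nu=\nu[F]$ in $\Omega$, so $F$ is a solution.

Let $F^-$ be the negative part of $F$, and let $y=\sup F^-/w$ over the time interval and $\Omega\times\mathbb R^3$. Given $N$, we may take $r_1$ and $\varepsilon$ so small that (5.7) forces $F^-=0$ for $\delta<|v|\le N$. Lemma 3.2 then gives
$$Q^+(F,F)\ge-2Q^+(|F|,F^-)\ge-C(\varepsilon+N^{-1})\,y\,\langle v\rangle w,$$
with $C$ independent of $N$.

Integrate $(\partial_t+v\cdot\nabla_x+\nu[F])F=Q^+(F,F)$ backwards. By (2.2), $F^-\le C(\varepsilon+N^{-1})yw$ for molecules arriving at the wall. Since $(\mathcal RF)^-\le\mathcal R(F^-)$, a bound of the same form holds for those leaving it, and hence everywhere. So $y\le C(\varepsilon+N^{-1})y$. Choosing $N$ large gives $y=0$. $\square$

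### 5.2 Proof of the existence of a time periodic solution

Consider the $T$-periodic pairs $(h,f)\in\mathbb B$ with $\|h\|_Y\le r_0$, where $r_0\le r_1/2$ is a small constant. They form a complete metric space under $d_Y$. By (3.4), (4.11), (4.12) and (5.2),
$$\|J\|_Y\le C\delta,\qquad\|\Phi(h,f)-J\|_Y\le C(\|h\|_Y^2+\varepsilon).\tag{5.8}$$
Since $Q(h,h)-Q(h',h')=Q(h+h',h-h')$, the same estimates and (5.6) show that $(\Phi,\Psi)$ has Lipschitz constant at most $C(r_0+\delta^{1/3})$.

We choose first $r_0$ and then $\varepsilon_0$ small. By (5.8) and Lemma 5.2 (i), $(\Phi,\Psi)$ is then a contraction of this space into itself. Its fixed point $(h_{per},f_{per})$ solves (2.6). Writing $J_{per}=J(h_{per},f_{per})$, we obtain from (5.8)
$$\|h_{per}\|_Y\le C\delta,\qquad\|h_{per}-J_{per}\|_Y\le C\varepsilon.\tag{5.9}$$

By Lemma 5.3, $F_{per}=\mu+h_{per}+f_{per}$ is a nonnegative solution. The bound in Theorem 2.1 follows from (5.9) and $|f_{per}|\le Cwe^{-\nu_0|x|}$. A time translation that preserves the wall data commutes with $(\Phi,\Psi)$, so it preserves the unique fixed point. This proves Theorem 2.1. $\square$

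### 5.3 Comparison with the free molecular flow

Put $w_\varepsilon=\varepsilon\langle v\rangle|v|^{-1}w$. By (5.2) and (5.9), $|h_{per}|\le Cw_\varepsilon$. By (5.1) and (5.5), the integral term in (2.5) obeys the same bound. Hence $|F_{per}-\mu|\le Cw_\varepsilon$ wherever $t_b=\infty$, and in particular for molecules arriving at the wall.

Since $\mathcal Rw_\varepsilon\le Cw_\varepsilon$, we get $b=\mathcal R\mu-\mu+O(w_\varepsilon)$. For $t_b<\infty$ it follows that
$$F_{per}-F_{fm}=(e^{-I(t_b)}-1)(F_{fm}-\mu)+O(w_\varepsilon).$$
Here $|F_{fm}-\mu|\le Cw$, and
$$0\le I(t_b)\le C\langle v\rangle t_b\le C(|x|+\varepsilon)\frac{\langle v\rangle}{|v|}.$$
This proves the pointwise estimate of Theorem 2.4. On the wall $|x|\le\varepsilon$, and integration against $v\,(v\cdot n)$ and $\frac12|v|^2(v\cdot n)$ gives the remaining assertions. $\square$

## 6 Stability

We first prove uniqueness for the initial value problem. Let $F\ge0$ and $F'$ be two solutions with the same initial value, on a bounded time interval. Their difference $g$ satisfies
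$$(\partial_t+v\cdot\nabla_x+\nu[F])g=Q^+(F+F',g)-F'\nu[g],\qquad g=\mathcal Rg\ \text{ on }\partial\Omega,\ v\cdot n>0.$$
Let $y(t)=\sup_{s\le t}[g(s)]_\infty$. By Lemma 3.2 the right side of the equation is at most $C\langle v\rangle w\,y(t)$, where $C$ depends on the two solutions. We have $\nu[F]\ge0$ and $\mathcal R(\langle v\rangle w)\le C\langle v\rangle w$. Integrating first along the rays in (2.2) and then along all rays gives $y(t)\le C\int_0^ty(s)\,ds$. Hence $g=0$.

### 6.1 Proof of the stability of the time periodic solution

Let $g_0=F_0-F_{per}(0)$, extended by zero. Consider the pairs $(h,f)\in\mathbb B$ that coincide with $(h_{per},f_{per})$ for $t\le0$ and lie within $d_X$-distance $r_0$ of it. They form a complete metric space, and each of them satisfies $\|h\|_Y\le C(r_0+\delta)$.

For such a pair, let $g=0$ for $t\le0$. For $t>0$ let $g$ solve
$$(\partial_t-\mathcal A)g=Q(h,h)-Q(h_{per},h_{per})+\mathcal K(J-J_{per}),\qquad g|_{t=0+}=g_0.$$
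Define $\Phi_1(h,f)=h_{per}+(J-J_{per})+g$. The maps $J$ and $\Psi$ involve no future times, so $(\Phi_1,\Psi)$ again equals $(h_{per},f_{per})$ for $t\le0$.

For two pairs, the quadratic terms differ by $S_1=Q(h+h',h-h')$, and $PS_1=0$. Here we use the integrability of the periodic solution. Since $\frac1{q'}=\frac1p+\frac12$ and $\frac12=\frac1p+\frac1q$, (3.4) gives
$$\begin{aligned}
[S_1]_{q';3/4}&\le C\|h+h'\|_{p;0}\,\|h-h'\|_{2;3/4},\\
[S_1]_{2;\beta}&\le C\|h+h'\|_{p;0}\,\|h-h'\|_{q;\beta},\\
[S_1]_{\infty;\beta}&\le C\|h+h'\|_{\infty;0}\,\|h-h'\|_{\infty;\beta}.
\end{aligned}\tag{6.1}$$
By (4.10), (5.6) and (6.1), the Lipschitz constant of $(\Phi_1,\Psi)$ in $d_X$ is at most $C(r_0+\delta^{1/3})$. This is at most $\frac12$ after decreasing $r_0$ and $\varepsilon_0$.

The center $(h_{per},f_{per})$ is moved by $\|e^{t\mathcal A}g_0\|_X\le C\eta$. If $C\eta_0\le r_0/2$, the map therefore preserves the space, and it has a fixed point with
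$$\|h-h_{per}\|_X\le C\eta.\tag{6.2}$$

The quantities $D_\pm=|f-f_{per}|_{\pm;\beta}$ are finite. By (5.3) and (6.2),
$$D_+\le C(\eta+\delta D_++\varepsilon D_-),\qquad D_-\le C(\eta+D_++\varepsilon D_-).$$
Thus $D_++D_-\le C\eta$, that is,
$$|f-f_{per}|\le C\eta(1+t)^{-\beta}e^{-\nu_0|x|}w.\tag{6.3}$$

The fixed point satisfies (2.3) for $t>0$. Along characteristics, $F=\mu+h+f$ takes the initial value $F_{per}(0)+g_0=F_0$. By Lemma 5.3 it is a nonnegative solution. The estimates of Theorem 2.2 follow from (6.2), (6.3) and interpolation between $L^2$ and $L^q$. $\square$

### 6.2 Proof of attainability

Consider the pairs $(h,f)\in\mathbb B$ that vanish for $t\le0$, satisfy $\|h\|_Y\le r_0$, and lie within $d_Z$-distance $1$ of $(h_{per},f_{per})$. The distance is taken over the whole time axis. This set is complete by Fatou's lemma. For small $\varepsilon$ it contains $1_{t>0}(h_{per},f_{per})$.

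We apply the map $(\Phi,\Psi_0)$, whose values vanish for $t\le0$. The last two inequalities in (6.1) hold with $\tau$ in place of $\beta$. Hence (4.14) and (5.6) show that this map has Lipschitz constant at most $C(r_0+\delta^{1/3})\le\frac12$ in $d_Z$. This bound applies to all pairs in $\mathbb B$ with $\|h\|_Y\le r_0$, including $(h_{per},f_{per})$.

At the periodic pair, $\Psi_0$ and $\Psi$ differ only in the boundary term of (2.5), and only where $t_b\ge t_+$. Therefore
$$|\Psi_0(h_{per},f_{per})-f_{per}|\le Ce^{-\nu_0t_+}e^{-\nu_0|x|}w.\tag{6.4}$$
It follows that the image of our set lies within distance $\frac12+C\delta^{1/3}\le1$ of the periodic pair.

To bound the image in $Y$, write
$$\mathcal KJ=1_{t>0}\,\mathcal KJ_{per}+1_{t>0}\,\mathcal K(J-J_{per}).$$
Apply (4.12) to the first term, (4.13) and (5.6) to the second, and (4.11) to $Q(h,h)$. This gives
$$\|\Phi(h,f)\|_Y\le C(\delta^{1/3}+r_0^2)\le r_0.$$

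The map thus has a fixed point in our set. By Lemma 5.3, $F=\mu+h+f$ is a nonnegative solution for $t>0$, with $F(0)=\mu$. We have $\|h-h_{per}\|_Z\le1$. Using (5.3) and (6.4) as in the derivation of (6.3), we also obtain $|f-f_{per}|_{\pm;\tau}\le C$. These two bounds prove Theorem 2.3. $\square$
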